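\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\GW}{\mathcal{GW}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Oi}{\Omega^\infty}
\newcommand{\lra}{\longrightarrow}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
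\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\TAQ}{TAQ}
\DeclareMathOperator{\Sect}{Sec}
\DeclareMathOperator{\Lab}{Lab}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Moduli spaces without stabilisation]{Moduli spaces of even dimensional manifolds without stabilisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact manifold of dimension $2n \geq 6$ with non-empty boundary and any fundamental group. We describe the space of manifolds tangentially homotopy equivalent to $M$, integrally and in all degrees. It maps to the fibre of a map from a Madsen--Tillmann space to Grothendieck--Witt theory. The fibres of this comparison are limits of towers of principal fibrations with one layer for each connected graph $\Gamma$ whose vertices have valence at least three. The layer is the infinite loop space of an explicit Thom spectrum over $\Map(\Gamma,M)\hq\Aut(\Gamma)$.
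\end{abstract}
\maketitle

\section{Introduction and statement of results}

Galatius and Randal-Williams (\cite{GRW1, GRW2}) showed that the homology of the moduli space $B\Diff_\partial(M)$ of a simply-connected manifold of dimension $d=2n \geq 6$ can be computed from a Thom spectrum, in degrees up to about half the number of $S^n \times S^n$ summands of $M$. For a disc or an aspherical manifold this number is zero. The older approach by surgery and pseudoisotopy theory, completed by Weiss and Williams (\cite{WW}), applies to every $M$. It is confined to the pseudoisotopy stable range, for which Igusa's bound (\cite{Igusa}) is about $d/3$. In this paper we give a description which is subject to neither restriction.

Throughout, $M$ is a compact connected smooth manifold of dimension $d = 2n \geq 6$ with non-empty boundary.

\begin{definition}
The \emph{tangential structure space} of $M$ is
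$$\cS(M) = \coprod_{[N]} \mathrm{Bun}^{\simeq}_\partial(TN,TM) \hq \Diff_\partial(N).$$
Here $N$ runs over the diffeomorphism classes of compact manifolds with $\partial N = \partial M$, and $\mathrm{Bun}^{\simeq}_\partial$ denotes the space of bundle maps which are the identity over the boundary and cover a homotopy equivalence.
\end{definition}

The monoid $\hAut_\partial(TM) = \mathrm{Bun}^{\simeq}_\partial(TM,TM)$ acts on this space, and there is a fibre sequence
\begin{equation}\label{eq:structure}
\cS(M) \lra \coprod_{[N]} B\Diff_\partial(N) \lra B\hAut_\partial(TM),
\end{equation}
with the union taken over those $N$ which occur in $\cS(M)$. Thus $\cS(M)$ is the difference between the moduli space and homotopy theory. A closed manifold is treated by removing a disc, which changes its moduli space by a fibration whose fibre is the frame bundle.

Our description has three ingredients. The first is $\cN(M) = \Oi (M^{-TM})$. This is the Madsen--Tillmann space of the tangential structure $\theta \colon M \to BO(d)$ classifying $TM$, and also the space of tangential normal invariants. The second is the Grothendieck--Witt space $\GW(M)$, the group completion of the space of non-degenerate quadratic forms over the ring spectrum $\bS[\Omega M]$ (Definition~\ref{def:form}).

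The third ingredient is indexed by graphs. By a \emph{graph} we mean a finite connected graph whose vertices have valence at least $3$. Loops and multiple edges are allowed, and automorphisms permute half-edges. We write $V$ and $E$ for the sets of vertices and edges of $\Gamma$.

\begin{definition}
Let $\tau_\Gamma$ be the $\Aut(\Gamma)$-equivariant virtual vector bundle on $\Map(\Gamma,M)$ whose fibre at $f$ is the difference of cellular cochain groups
$$C^0(\Gamma;f^*TM) - C^1(\Gamma;f^*TM).$$
The \emph{graph spectrum} of $\Gamma$ is the Thom spectrum
$$\bG_\Gamma(M) = \big(\Map(\Gamma,M)^{-\tau_\Gamma - \bR^E}\big)_{h\Aut(\Gamma)}.$$
\end{definition}

One may think of $\tau_\Gamma + \bR^E$ as the tangent bundle of the space of metric graphs of shape $\Gamma$ mapping to $M$.

\begin{theorem}\label{thm:main}
There is a map $\sigma \colon \cN(M) \to \GW(M)$, with homotopy fibre $\cL(M)$, and a lift
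$$\cS(M) \lra \cL(M)$$
of the Pontryagin--Thom map, with the following property. Every homotopy fibre $\cG$ of this lift is the limit of a tower of principal fibrations
$$\cdots \lra \cG_2 \lra \cG_1 \lra \cG_0 = *,$$
in which $\cG_i \to \cG_{i-1}$ has fibre $\Oi \bG_{\Gamma_i}(M)$. Here $\Gamma_1, \Gamma_2, \ldots$ is a list of the isomorphism classes of graphs, in which the number of edges is non-decreasing.
\end{theorem}

If $w = |E|-|V|$ then $w \geq 1$ and $1 \leq |V| \leq 2w$. The bottom cells of $\bG_\Gamma(M)$ therefore have dimension
\begin{equation}\label{eq:bottom}
(d-1)w - |V| \geq (d-3)w.
\end{equation}
Only finitely many graphs contribute in each degree, and we obtain a strongly convergent spectral sequence $\bigoplus_\Gamma \pi_*\bG_\Gamma(M) \Rightarrow \pi_*\cG$. The case $w=1$ of \eqref{eq:bottom} gives the following.

\begin{corollary}\label{cor:range}
The map $\cS(M) \to \cL(M)$ is $(d-3)$-connected.
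\end{corollary}

This is a surgery sequence for diffeomorphism groups in about three times Igusa's range. The range cannot be improved. For $M = S^1 \times D^{d-1}$ the group $\pi_{d-3}\cS(M)$ has infinite rank by a theorem of Budney and Gabai (\cite{BG1}), whereas $\pi_{d-3}\cL(M)$ has finite rank by the results recalled in Section~\ref{sec:hyp}.

For $M=D^d$ smoothing theory gives $\cS(M) \simeq \Omega^d\mathrm{Top}(d)$. The theorem then builds this space from the sphere spectrum, its Grothendieck--Witt theory, and Thom spectra over the classifying spaces of the finite groups $\Aut(\Gamma)$. Rationally the spectral sequence starts with the graded vector space underlying Kontsevich's graph complex.

\begin{remark}
The theorem determines the layers of the tower but not its $k$-invariants. We expect the first differential to be given by splitting vertices, and $\sigma$ to agree with the corresponding map of Weiss and Williams. We neither prove nor use these statements. We prove nothing about manifolds of odd dimension.
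\end{remark}

\subsection{Closed aspherical manifolds}

The layers alone already give information far beyond the range of Corollary~\ref{cor:range}. Here is an example, which applies to all closed negatively curved manifolds of these dimensions.

\begin{corollary}\label{cor:hyp}
Let $W$ be a closed aspherical smooth manifold of even dimension $d \geq 6$ with word-hyperbolic fundamental group. For $j \geq 3$ the vector space $\pi_j(B\Diff(W)) \otimes \bQ$ is finite-dimensional, unless
$$(d-3)w \leq j \leq (d-1)w \quad\text{for some integer } w \geq 1.$$
\end{corollary}

There are gaps between these bands up to degree about $d^2/2$. At the start of the first band, Budney and Gabai (\cite{BG2}) have shown that $\pi_{d-3}(B\Diff(W))$ is not finitely generated when $W$ is hyperbolic.

\subsection{Earlier work}

The idea of using manifolds of infinite genus to study those of genus zero is due to Weiss (\cite{Weiss}), and was developed by Kupers (\cite{Kupers}). With it Kupers and Randal-Williams (\cite{KRW2}) and Krannich and Randal-Williams (\cite{KrRW}) computed rational homotopy groups of $B\Diff_\partial(D^d)$ beyond Igusa's range, and the band pattern first appeared in \cite{KRW2}. Solid tori were treated in a range of degrees by Bustamante and Randal-Williams (\cite{BRW}) and by Lobo Fernandes and Mu\~noz-Ech\'aniz (\cite{FM}). Krannich and Kupers (\cite{KK}) compared moduli spaces of general manifolds with embedding calculus.

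Graphs entered the subject through Kontsevich (\cite{Kon}) and Watanabe (\cite{Wat}). The expectation that $K$-theory and graph homology together govern discs rationally is discussed in \cite{ICM}. Theorem~\ref{thm:main} is an integral form of that expectation, for an arbitrary manifold of even dimension. Our view of $\GW(M)$ as an algebraic counterpart of $\cN(M)$ comes from \cite{Nine} and \cite{HS}.

Two further ideas are borrowed. Enlarging the tangential structure in order to reach twisted coefficients is a method of Randal-Williams, see \cite{KRW1}. Lemma~\ref{lem:wick} is a version over $\bS[\Omega M]$ of the invariant theory behind Kontsevich's graphs, and is close in spirit to the work of Djament and Vespa (\cite{DV}).

\subsection{Method of proof}

A manifold with an $n$-connected $\theta$-structure has a surgery kernel, which is a quadratic form over $\bS[\Omega M]$. For a finite set $T$ we consider manifolds whose kernel is split as an orthogonal sum indexed by $T$. When $T = \emptyset$ the kernel vanishes and we obtain $\cS(M)$.

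When $T \neq \emptyset$ we stabilise every summand, and the homology becomes computable. The theorem of Galatius and Randal-Williams disposes of one summand and produces the vertices of the graphs. Invariant theory disposes of the others and produces the edges. We then use the disjunction theorems of Goodwillie and Klein to recover the case $T=\emptyset$ from the plus constructions of the others.

\section{Techniques}\label{sec:tech}

We work with $\infty$-categories, so all limits, colimits and fibres are homotopy invariant. We write $\bS[X] = \Sigma^\infty_+X$. A spectrum is \emph{$c$-connective} if its homotopy groups vanish below degree $c$. A map of spaces is $c$-connected if its fibres are $(c-1)$-connected, so $0$-connected means surjective on $\pi_0$.

\subsection{Cubes}

A cube is \emph{$c$-cartesian} if the map from its initial vertex to the limit of the others is $c$-connected. The term $c$-cocartesian is defined dually.

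\begin{lemma}\label{lem:BM}
Let $X$ be a $k$-cube of spaces, $k \geq 1$.
\begin{enumerate}[(i)]
\item If all faces of positive dimension, including $X$ itself, are $0$-cartesian, then the total cofibre of $\bS[X]$ is $k$-connective.
\item Suppose the vertices are simply-connected, and for $1 \leq j \leq k$ each $j$-dimensional face of $\bS[X]$ has $3\lceil 2j/3\rceil$-connective total cofibre. Then $X$ is $\lceil 2k/3\rceil$-cartesian.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c_1 \leq c_2 \leq \cdots$. By \cite[Theorems 2.5 and 2.6]{G2}, if all $j$-faces are $c_j$-cartesian then $X$ is $\min(k-1+\sum c_{j_a})$-cocartesian, and if they are $c_j$-cocartesian then $X$ is $\min(1-k+\sum c_{j_a})$-cartesian. The minima are over partitions $k=\sum j_a$. For (i) take $c_j=0$. For (ii) the Hurewicz theorem allows us to take $c_j = 3\lceil 2j/3\rceil-1 \geq 5j/3$.
\end{proof}

\subsection{Acyclic maps and group completion}\label{sec:gc}

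A map is \emph{acyclic} if its fibres have the homology of a point. Such maps are closed under base change, composition and filtered colimits. If $X \to X'$ is acyclic and the fundamental groups of $X''$ are solvable, then $\Map(X',X'') \to \Map(X,X'')$ is an equivalence. For $X$ connected with $H_1(X)=0$ we write $X^+$ for its simply-connected plus construction.

Let $\cC$ be an $E_\infty$-monoid with a countable family of points $c_i$, $i \in \Lambda$. For finite $I \subset \Lambda$ let $\cC_I$ be a copy of $\cC$, based at $\sum_{i \in I} c_i$. For $I \subset I'$ let $\cC_I \to \cC_{I'}$ add the $c_i$ with $i \in I' \setminus I$. Here and later, \emph{an object indexed by an infinite set is the colimit of those indexed by its finite subsets}. Addition gives maps $\cC_I \times \cC_J \to \cC_{I \sqcup J}$, and subtracting the basepoint gives maps $\cC_I \to \cC^{\mathrm{gp}}$ which are coherently compatible with all of these.

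The group completion theorem, in the form of \cite{RW}, says the following. Suppose that for each finite $I_0 \subset I$, every element of $\pi_0\cC$ is a summand of a finite subsum of $(c_i)_{i \in I \setminus I_0}$. Then $\cC_I \to \cC^{\mathrm{gp}}$ is acyclic.

\subsection{Filtrations}\label{sec:filt}

A filtration $F=F^0 \leftarrow F^1 \leftarrow \cdots$ of a functor to spectra is \emph{convergent} if the connectivity of $F^j$ tends to infinity, uniformly in the argument. Suppose $F$ has a convergent filtration, each of whose quotients has a convergent filtration. If the resulting subquotients are finite sums of functors $F_a$, each occurring once, we say that $F$ \emph{has layers} $F_a$.

Write $\Sym(X) = \bigoplus_j (X^{\otimes j})_{h\Sigma_j}$, and $\TAQ(A)$ for the indecomposables of an augmented $E_\infty$-ring $A$. This functor preserves colimits, $\TAQ(\Sym X)=X$, and $\TAQ(\bS[\cC])$ is the connective spectrum of $\cC^{\mathrm{gp}}$ (see \cite{BaMa}; all three follow from the adjunction with trivial square-zero extensions). It is also defined for filtered and graded rings, and commutes with taking the associated graded. Since it is the realisation of a bar construction made of extended powers, it preserves connectivity estimates which are additive in the filtration and grading.

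\begin{lemma}\label{lem:torsor}
Let $Y$ be an $n$-connective spectrum and $P$ a torsor under $\Oi Y$. Then $\bS[P]$ has a filtration with associated graded $\Sym(Y)$, whose $j$th stage is $jn$-connective. The filtration and the identification are symmetric monoidal and natural in $(Y,P)$.
\end{lemma}
\begin{proof}
Give $A=\bS[\Oi Y]$ the derived filtration by powers of its augmentation ideal, see \cite[\S 5.4]{GKRW}. This construction preserves colimits of $E_\infty$-rings, in particular tensor products, and on free algebras it is the filtration by word length. Resolving $A$ by free algebras on $n$-connective spectra shows that $F^jA$ is $jn$-connective and that $\mathrm{gr}\, A = \Sym(\TAQ A) = \Sym(Y)$. Now take $\bS[P] \otimes_A F^\bullet A$. The map $A \to \mathrm{gr}\, A$ factors through $\bS$, and $\bS[P] \otimes_A \bS = \bS$, so the associated graded is again $\Sym(Y)$.
\end{proof}

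\subsection{Functors of finite sets}

The following proposition will produce the tower.

\begin{proposition}\label{prop:tower}
Let $\Psi$ be a functor from finite sets to pointed spaces. Suppose that
\begin{enumerate}[(i)]
\item $\Psi(\emptyset) \simeq \lim_T \Psi(T)$, the limit over non-empty finite subsets $T \subset \bN$;
\item on pointed sets $\Psi \simeq \Oi\bk$, where $\bk$ has layers
$$T \longmapsto \big(E_a \otimes (\Sigma^\infty T)^{\otimes S_a}\big)_{hG_a}.$$
Here $G_a$ is a finite group acting on a connective spectrum $E_a$ and on a non-empty finite set $S_a$, and each value of $|S_a|$ occurs finitely often.
\end{enumerate}
Then $\Psi(\emptyset)$ is the limit of a tower of principal fibrations over a point, with fibres $\Oi(E_a \otimes S^{-\bR^{S_a}})_{hG_a}$ in order of non-decreasing $|S_a|$.
\end{proposition}
\begin{proof}
Extend $\Psi$ to all spaces, and $\bk$ with its filtrations to all pointed spaces, so as to preserve sifted colimits. Then (ii) continues to hold, since $\Oi$ preserves sifted colimits of connective spectra. We use Goodwillie's Taylor approximations $P_e$ and derivatives $\partial_e$ (\cite{G3}).

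Let $F$ be a functor from pointed spaces to $c$-connective spectra which preserves sifted colimits. As $S^m$ has a simplicial model which is trivial below degree $m$, the $e$th cross effect of $F$ at $(S^m, \ldots, S^m)$ is $(c+em)$-connective. Hence $\partial_eF$ and the values of $P_eF$ are $c$-connective. We apply this to the stages of the filtrations of $\bk$, whose layers are homogeneous of degrees $|S_a|$. It follows that the Taylor tower of $\bk$ converges, and that $\partial_e\bk$ has a finite filtration with quotients $(\bS[\Sigma_e] \otimes E_a)_{hG_a}$ for $|S_a|=e$.

Thus $\Psi(T) \simeq \lim_e P_e\Psi(T)$ for $T \neq \emptyset$. The cube of subsets of a finite set is strongly cocartesian, so $P_e\Psi$ satisfies (i). Therefore
$$\Psi(\emptyset) \simeq \lim_T \lim_e P_e\Psi(T) \simeq \lim_e P_e\Psi(\emptyset).$$
The maps $P_e\Psi \to P_{e-1}\Psi$ are principal fibrations, and homogeneous functors of unpointed spaces are determined by their restrictions to pointed spaces (\cite[Lemma 2.2 and Theorems 2.1, 4.1]{G3}). So the $e$th fibre is
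$$X \longmapsto \Oi\big(\partial_e\bk \otimes \mathrm{fib}(\bS[X] \to \bS)^{\otimes e}\big)_{h\Sigma_e}.$$
At $X=\emptyset$ this is $\Oi(\partial_e\bk \otimes S^{-\bR^e})_{h\Sigma_e}$. The finite filtration of $\partial_e\bk$ factors the $e$th principal fibration into ones of the stated form.
\end{proof}

\section{Algebra}\label{sec:alg}

\subsection{Quadratic forms}

A \emph{module} is a parametrised spectrum $Z=(Z_x)_{x \in M}$, or equivalently an $\bS[\Omega M]$-module. We write $x_!$ for the left adjoint of $Z \mapsto Z_x$, and set
$$\textstyle\int Z = \colim\limits_{x \in M}\, S^{-T_xM} \otimes Z_x, \qquad B(Z,Z') = \int Z \otimes Z', \qquad \Theta(Z) = \int \Sigma^\infty\Oi Z,$$
where the operations under the integral are fibrewise. We evaluate $\Theta$ only on $n$-connective modules. The Taylor tower of $\Sigma^\infty\Oi$ then gives a convergent filtration of $\Theta$ by $(v-2)n$-connective functors $\Theta_{\geq v}$, with quotients
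$$\textstyle\Theta_v(Z) = \big(\int Z^{\otimes v}\big)_{h\Sigma_v}, \qquad v \geq 1.$$
We write $\Theta_{\leq 2} = \Theta/\Theta_{\geq 3}$.

Call a module \emph{projective} if it is a retract of a finite sum of modules $x_!S^n$. For $K$ projective, $B(K,-) \simeq \hom(DK,-)$ for a projective module $DK$, because $B(x_!S^n,Z) \simeq S^{n-T_xM} \otimes Z_x$.

\begin{definition}\label{def:form}
A \emph{form} is a projective module $K$ with a point $\omega \in \Oi\Theta_2(K)$ whose symmetrisation $\bar\omega \in \Oi B(K,K)$ is an equivalence $DK \to K$. A \emph{morphism} $(K,\omega) \to (K',\omega')$ is a map $\phi \colon K \to K'$ with a path $\phi_*\omega \simeq \omega'$, and $\Mor(K,K')$ is the space of these. We write $\cQ$ for the space of forms, an $E_\infty$-monoid under orthogonal sum, and set $\GW = \GW(M) = \cQ^{\mathrm{gp}}$.
\end{definition}

For a form $K$, the class $\bar\omega$ gives an equivalence $\hom(K,Z) \simeq B(K,Z)$. The monoid $\pi_0\cQ$ is that of non-singular $(-1)^n$-quadratic forms on projective $\bZ[\pi_1M]$-modules, so every form is a summand of a hyperbolic form on a free module.

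\begin{lemma}\label{lem:split}
For forms $K$ and $V$, the fibre of $- \oplus V \colon \cQ \to \cQ$ over $K$ is $\Mor(K,V)$.
\end{lemma}
\begin{proof}
Fix a morphism $\phi \colon K \to V$. We have $\Theta_2(K' \oplus V) = \Theta_2(K') \oplus B(K',V) \oplus \Theta_2(V)$. So extending $\phi$ to an equivalence of forms $K \simeq K' \oplus V$ means giving a map $\psi \colon K \to K'$ and a nullhomotopy of $(\psi \otimes \phi)\bar\omega$, such that $(\psi,\phi)$ is an equivalence. Regard $(1 \otimes \phi)\bar\omega$ as a map $j \colon DV \to K$. Then $\phi j$ is an equivalence, as $V$ is a form. The data therefore amount to a module $K'$ with an equivalence $\mathrm{cofib}(j) \to K'$, and these form a contractible space.
\end{proof}

For an $n$-connective module $Z$, let $\cQ_{/Z}$ be the $E_\infty$-monoid of forms $(K,\omega)$ equipped with an arbitrary map of modules $\phi \colon K \to Z$.

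\begin{proposition}\label{prop:alg}
The map $(K,\phi) \mapsto (K,\phi_*\omega)$ induces an equivalence
$$a \colon (\cQ_{/Z})^{\mathrm{gp}} \lra \GW \times \Oi\Theta_2(Z).$$
\end{proposition}
\begin{proof}
Both sides preserve sifted colimits in $Z$, so we may assume that $Z$ is projective. Let $Z' = Z \oplus DZ$, and let $h \in \Oi\Theta_2(Z')$ be the hyperbolic form. For any $q \in \Oi\Theta_2(Z)$ the pair $(Z',q+h)$ is a form, and with its projection to $Z$ it defines a point $\mu(q) \in \cQ_{/Z}$. Define
$$b \colon \GW \times \Oi\Theta_2(Z) \lra (\cQ_{/Z})^{\mathrm{gp}}, \qquad b(K,q) = (K,0)+\mu(q).$$
Then $ab(K,q) = (K+(Z',q+h),q)$, so $ab$ is an equivalence.

For $(K,\phi) \in \cQ_{/Z}$, the map $(\phi,\mathrm{id}) \colon K \oplus Z' \to Z'$ is a morphism of forms over $Z$ from $(K,\phi)+\mu(0)$ to $\mu(\phi_*\omega)$. By Lemma~\ref{lem:split} we obtain
$$(K,\phi)+\mu(0) \simeq (K',0)+\mu(\phi_*\omega)$$
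for a form $K'$, naturally in $(K,\phi)$. So the group completion map of $\cQ_{/Z}$, translated by $\mu(0)$, factors through $b$. It follows that a class in $H_*(\cQ_{/Z})$ which is killed by $a$ is already zero in the group completion. As $H_*((\cQ_{/Z})^{\mathrm{gp}}) = H_*(\cQ_{/Z})[\pi_0^{-1}]$, the map $a$ is injective on homology. It is thus a homology equivalence of infinite loop spaces.
\end{proof}

Fix a form $\sH$ such that $\sH \oplus \sH$ is hyperbolic on a non-zero free module; we shall specify it in Section~\ref{sec:top}. Fix also a countably infinite set $\Lambda$. We form the spaces $\cQ_I$ of Section~\ref{sec:gc} with all $c_i=\sH$, and set
$$\cA_I = \mathrm{fib}(\cQ_I \to \GW).$$
These are pointed spaces, with coherent sum maps $\cA_I \times \cA_J \to \cA_{I \sqcup J}$.

\begin{corollary}\label{cor:acyclic}
If $I$ is infinite then $\cA_I$ is acyclic, and $\colim_{K \in \cA_I} K_x \simeq 0$ for each $x \in M$.
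\end{corollary}
\begin{proof}
The first claim is the group completion theorem. If $Z$ is $(n+1)$-connective then $\pi_0\cQ_{/Z} = \pi_0\cQ$, so that theorem also applies to $\cQ_{/Z}$. Taking fibres over $\GW$ in Proposition~\ref{prop:alg} gives
$$\colim_{K \in \cA_I} \bS[\Oi B(K,Z)] \simeq \bS[\Oi\Theta_2(Z)].$$
Linearising in $Z$ shows that $\colim_{\cA_I} B(K,Z) \simeq 0$ for all bounded below $Z$. Now take $Z = x_!S^{T_xM}$.
\end{proof}

\subsection{Forms with higher products}

For a form $(K,\omega)$, let $P(K)$ be the fibre of $\Oi\Theta(K) \to \Oi\Theta_{\leq 2}(K)$ over the image of $\omega$. It is a torsor under $\Oi\Theta_{\geq 3}(K)$, and so is non-empty and $(n-1)$-connected. It is functorial for morphisms of forms, and lax symmetric monoidal for orthogonal sum.

A \emph{union of corollas} $c$ consists of a finite set of vertices $v$, each having a point $x_v \in M$ and a finite set of at least three half-edges. For a half-edge $s$ at $v$ write $x_s=x_v$, and set
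$$F_c(K) = \bigotimes_v S^{-T_{x_v}M} \otimes \bigotimes_s K_{x_s}.$$
Let $\mathrm{Cor}$ be the space of unions of corollas, and $\mathrm{Cor}_{j,m}$ the part with $j$ vertices and $m \geq 3j$ half-edges. Lemma~\ref{lem:torsor} filters $\bS[P(K)]$ with associated graded $\Sym(\Theta_{\geq 3}K)$, and we filter this in turn using the $\Theta_{\geq v}$. Thus $\bS[P(K)]$ has layers
\begin{equation}\label{eq:corollas}
\colim_{c \in \mathrm{Cor}_{j,m}} F_c(K), \quad\text{which are $n(m-2j)$-connective.}
\end{equation}

\begin{definition}
For a finite set $T$, let $\cR_T$ be the $E_\infty$-monoid of tuples of forms $(K_t)_{t \in T}$ with a point of $P(\bigoplus_t K_t)$. Let $\bk(T_+)$ be the fibre of the map of connective spectra associated to $\cR_T^{\mathrm{gp}} \to \GW^T$.
\end{definition}

This is a functor of the pointed set $T_+$. A pointed map acts by adding the forms in each fibre, and projecting away those sent to the basepoint.

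\begin{theorem}\label{thm:graphs}
The functor $\bk$ has one layer for each graph $\Gamma$, namely
$$T_+ \longmapsto \big(\Map(\Gamma,M)^{-\tau_\Gamma} \otimes \bS[T]^{\otimes E}\big)_{h\Aut(\Gamma)}.$$
\end{theorem}

\section{Proof of Theorem \ref{thm:graphs}}

Let $F$ be a functor from projective modules to spectra. The inclusions $K \to K \oplus K'$ make the colimit below a module over $\bS[\cQ^T]$, and we set
$$\langle F \rangle = \Big(\colim_{(K_t) \in \cQ^T} F\big(\textstyle\bigoplus_t K_t\big)\Big) \otimes_{\bS[\cQ^T]} \bS.$$
This is natural in $T_+$ and preserves colimits in $F$. Orthogonal sum makes it lax symmetric monoidal for the pointwise tensor product of functors.

\begin{lemma}\label{lem:wick}
For a finite family $(Z_s)_{s \in S}$ of bounded below modules there is an equivalence
$$\Big\langle \bigotimes_{s \in S} B(-,Z_s) \Big\rangle \simeq \bigoplus_{\rho}\ \bigotimes_{\{s,s'\} \in \rho} \big(B(Z_s,Z_{s'}) \otimes \bS[T]\big),$$
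where $\rho$ runs over the perfect matchings of $S$. It is natural in $T_+$, in the $Z_s$ and in bijections of $S$, and products correspond to unions of matchings.
\end{lemma}
\begin{proof}
Let $Z$ be $(n+1)$-connective. The cofibre of the map of $E_\infty$-monoids $\cQ^T \to (\cQ_{/Z})^T$ is connected, hence grouplike, so it can be computed after group completion. Proposition~\ref{prop:alg} therefore gives a natural equivalence of $E_\infty$-rings
$$\big\langle \bS[\Oi B(-,Z)] \big\rangle \simeq \bS\big[\Oi(\Theta_2(Z) \otimes \bS[T])\big].$$
Put $Z = \bigoplus_s Z_s$ and multilinearise. That is, make both sides reduced in each variable, and replace each resulting functor $G$ of $Z_s$ by $\colim_k \Sigma^{-k}G(\Sigma^kZ_s)$. These operations commute with $\langle - \rangle$, and the linearisation of $\Sigma^\infty\Oi$ is the identity, so the left side becomes that of the lemma. The right side is a tensor product of factors
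$$\bS\big[\Oi(\Theta_2(Z_s) \otimes \bS[T])\big] \quad\text{and}\quad \bS\big[\Oi(B(Z_s,Z_{s'}) \otimes \bS[T])\big].$$
Split each into $\bS$ and its reduced part. By connectivity, a summand survives only if it uses each variable exactly once, and these summands are indexed by perfect matchings. The claim about products follows by multilinearising the multiplication.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
By Lemma~\ref{lem:torsor}, $\bS[\cR_T] = \colim_{\cQ^T}\bS[P]$ is a filtered augmented $E_\infty$-ring whose $j$th stage is $jn$-connective. Its associated graded is $\colim_{\cQ^T}\Sym(\Theta_{\geq 3})$, with $\bS[\cQ^T]$ in grading $0$. Applying $\TAQ$ gives a convergent filtration of the spectrum of $\cR_T^{\mathrm{gp}}$, whose first stage is $\bk(T_+)$. Since $\TAQ$ preserves pushouts, the associated graded of $\bk(T_+)$ is $\TAQ\langle \Sym(\Theta_{\geq 3}) \rangle$. Filtering by the $\Theta_{\geq v}$ gives a convergent filtration in each grading, and the total associated graded is $\TAQ(A)$ for the $E_\infty$-ring
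$$A = \colim_{c \in \mathrm{Cor}} \langle F_c \rangle.$$

As $K_x = B(K,x_!S^{T_xM})$, Lemma~\ref{lem:wick} writes $\langle F_c \rangle$ as a sum over the matchings of the half-edges of $c$. Each matching glues $c$ into a disjoint union of graphs. The factor $B(x_!S^{T_xM}, y_!S^{T_yM})$ belonging to an edge is the Thom spectrum of
$$T_xM + T_yM - T_zM$$
over the space of paths from $x$ to $y$, where $z$ is the midpoint. Equivariantly for reversal of the edge, this bundle is $T_zM$ tensored with the orientation line of the edge. That is the contribution of the edge to $C^1(\Gamma;f^*TM)$. The vertices contribute $-C^0(\Gamma;f^*TM)$.

Let $\langle F_c \rangle^{\mathrm{conn}}$ be the summand given by the matchings which produce a single graph. It is functorial in $c$, and we have shown that
\begin{equation}\label{eq:conn}
\colim_{c \in \mathrm{Cor}} \langle F_c \rangle^{\mathrm{conn}} \simeq \bigoplus_{[\Gamma]} \big(\Map(\Gamma,M)^{-\tau_\Gamma} \otimes \bS[T]^{\otimes E}\big)_{h\Aut(\Gamma)}.
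\end{equation}
The functor $c \mapsto \langle F_c \rangle$ is a commutative algebra for Day convolution on $\mathrm{Cor}$, so it receives a map from the free commutative algebra on its connected summand. The value of that free algebra at $c$ is a sum, over partitions of the vertices, of tensor products of connected summands. Since products correspond to unions of matchings, the map is an equivalence. Passing to colimits, $A$ is the free $E_\infty$-ring on \eqref{eq:conn}, which is therefore $\TAQ(A)$.
\end{proof}

\section{Topology}\label{sec:top}

\subsection{The kernel form}

A \emph{$\theta$-manifold} is a $d$-manifold $N$ with a bundle map $TN \to TM$. We write $\ell \colon N \to M$ for the underlying map and $N_x$ for its fibre over $x$.

Choose a chart $\bR^{d-1} \subset \partial M$, and identify $\Lambda$ with a set of widely spaced points in it. For $i \in \Lambda$ let $H_i$ be a copy of $W_{1,1} = S^n \times S^n \setminus \mathrm{int}\, D^d$, attached to $M$ along the unit disc around $i$. We call it a \emph{handle}. It has a $\theta$-structure given by the standard framing of \cite[\S 7.1]{GRW1} and a retraction onto that disc, the same for all $i$ up to translation.

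For finite $I \subset \Lambda$ let $H_I = \coprod_{i \in I} H_i$ and $M_I = M \cup H_I$. Let $\cM_I$ be the moduli space of compact $\theta$-manifolds $N$ having the same boundary and boundary structure as $M_I$, for which $\ell$ is $n$-connected. Attaching handles makes $\cM_I$ a functor of $I$. For $N \in \cM_I$ the map $\ell$ has degree one and is an equivalence on boundaries.

For a $\theta$-manifold $N$ and an $n$-connective module $Z$, let $\Sect(N,Z)$ be the space of sections of $\ell^*\Oi Z$ with compact support in the interior of $N$. Poincar\'e duality gives
$$\Sect(N,Z) \simeq \textstyle\Oi\int \bS[N_x] \otimes Z_x,$$
and under this equivalence extension by zero corresponds to the covariant functoriality of the right side. Applying the unit $\Oi Z \to \Oi\Sigma^\infty\Oi Z$, then Poincar\'e duality, then $\bS[N_x] \to \bS$, we obtain
$$\alpha \colon \Sect(N,Z) \lra \Oi\Theta(Z).$$
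For a form $V=(Z,\omega)$ let $\Lab(N,V)$ be the fibre over $\omega$ of the induced map to $\Oi\Theta_{\leq 2}(Z)$. Then $\alpha$ restricts to a map $\Lab(N,V) \to P(V)$.

\begin{lemma}\label{lem:kernel}
For $N \in \cM_I$ there is a form $K(N)$ with $\Lab(N,V) \simeq \Mor(K(N),V)$, naturally in $V$. It vanishes if and only if $\ell$ is a homotopy equivalence.
\end{lemma}
\begin{proof}
Let $K'(N)$ be the module with stalks $\mathrm{fib}(\bS[N_x] \to \bS)$. Its homology with coefficients in $\bZ[\pi_1M]$ is the surgery kernel of $\ell$. This is concentrated in degree $n$, where it is finitely generated and projective (\cite[Lemmas 2.2 and 2.3]{Wall}). Hence $K'(N)$ is projective, and it vanishes exactly when $\ell$ is an equivalence. Put $K(N) = DK'(N)$.

The fibre over $0$ of $\Sect(N,Z) \to \Oi\Theta_1(Z)$ is
$$\Oi B(K'(N),Z) = \Map(K(N),Z),$$
and $\alpha$ gives a natural map from this fibre to $\Oi\Theta_2(Z)$. By the Yoneda lemma that map is $\phi \mapsto \phi_*\omega_N$ for a point $\omega_N \in \Oi\Theta_2(K(N))$. The component of $\alpha$ in $B(Z,Z')$, for sections of $Z \oplus Z'$, is the integral of their product. So $\bar\omega_N$ induces the cup product pairing on the surgery kernel, which is non-singular by Poincar\'e duality. The description of $\Lab(N,V)$ is now immediate.
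\end{proof}

Carry out this construction for one handle with a disc in place of $M$, and push forward into $M$. This gives a form $\sH$ on $x_!(S^n \oplus S^n)$ and a point $h_i \in \Lab(H_i,\sH)$, the same for all $i$ up to translation. The form $\sH$ is induced from a quadratic refinement over $\bZ$ of the intersection form of $S^n \times S^n$, so $\sH \oplus \sH$ is hyperbolic. We use this form in Section~\ref{sec:alg}.

The map $\alpha$ is natural for embeddings of $\theta$-manifolds and additive for disjoint unions. Hence $\Lab(N,V)$ is a lax symmetric monoidal functor of $(N,V)$, and its map to $P(V)$ is monoidal. Adding the points $h_i$ therefore gives morphisms $K(N \cup H_J) \to K(N) \oplus \sH^J$, coherently in $J$. They are isomorphisms on homology, so are equivalences. We obtain a natural transformation
$$K \colon \cM_I \lra \cQ_I.$$
Let $\cY(I)$ be its fibre over the basepoint $\sH^I$. By Lemma~\ref{lem:kernel}, $\cY(\emptyset) = \cS(M)$.

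\subsection{Stable homology}

We use the theorem of Galatius and Randal-Williams in the following form, which has no hypothesis on fundamental groups.

\begin{theorem}[{\cite[Theorem 1.5]{GRW2}}]\label{thm:GRW}
Let $\theta' \colon B' \to BO(2n)$ be a map from a connected space. Consider the moduli space of compact $\theta'$-manifolds with a fixed non-empty boundary and with $n$-connected map to $B'$, and suppose it is non-empty. Form its colimit under attaching infinitely many copies of $W_{1,1}$ with standard structure. Then the Pontryagin--Thom map from this colimit to $\Oi MT\theta'$ is acyclic.
\end{theorem}

The target is strictly a torsor, which we trivialise using the manifolds $M_I$. In particular $\cM_I \to \cN = \cN(M)$ is acyclic when $I$ is infinite. Hence the composition $\cM_\Lambda \to \cQ_\Lambda \to \GW$ factors uniquely through a map
$$\sigma \colon \cN \lra \GW.$$
Writing $\cL$ for its fibre, we obtain maps $\cY(I) \to \cL$. For $I=\emptyset$ this is the map of Theorem~\ref{thm:main}.

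Fix a point of $\cL$, lying over $\nu \in \cN$, and let $\cX(I)$ be the fibre of $\cY(I) \to \cL$ over it. Our aim is to describe $\cG = \cX(\emptyset)$. If $\cF_I$ denotes the fibre of $\cM_I \to \cN$ over $\nu$, then the chosen point gives maps $\cF_I \to \cA_I$, and
$$\cX(I) = \mathrm{fib}(\cF_I \to \cA_I).$$

For a form $V$, let $\cM_I(V)$ be the space of $N \in \cM_I$ with a point of $\Lab(N,V)$. It is a functor of $I$ by extension by zero.

\begin{proposition}\label{prop:labelled}
If $I$ is infinite then $\cM_I(V) \to \cN \times P(V)$ is acyclic.
\end{proposition}
\begin{proof}
Write $V=(Z,\omega)$. Let $B'$ be the total space of the fibration $\Oi Z$ over $M$, and $\theta'$ the composition $B' \to M \to BO(d)$. A $\theta'$-structure which lies in the zero section on the boundary is a $\theta$-structure together with a section $s \in \Sect(N,Z)$. We have
$$\textstyle MT\theta' = \int \bS[\Oi Z] = M^{-TM} \oplus \Theta(Z),$$
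and the second component of the Pontryagin--Thom map is $\alpha$.

The map $N \to B'$ is $n$-connected if and only if $\ell$ is $n$-connected and $s_* \colon \pi_n(N_x) \to \pi_n(Z_x)$ is onto. Such an $s$ exists on $M_{I_0}$ for $I_0$ finite and large, so Theorem~\ref{thm:GRW} applies. Base change the resulting acyclic map along $P(V) \to \Oi\Theta(Z)$. The source becomes the subspace of $\cM_I(V)$ where $s_*$ is onto. This is all of it, because morphisms of forms are split surjective by Lemma~\ref{lem:split}.
\end{proof}

\subsection{Disjunction}

We need the following special cases of \cite[Theorems B and E]{GK}; for the version of (ii) with immersions see the remarks following Theorem E there.

\begin{theorem}[Goodwillie--Klein]\label{thm:GK}
Let $N$ be a $2n$-manifold, $n \geq 3$. Let $Q_1, \ldots, Q_r$ be compact $2n$-manifolds, with $Q_i$ obtained from a collar on $\partial_0Q_i \subset \partial Q_i$ by attaching handles of index at most $n$. Fix disjoint embeddings of the $\partial_0Q_i$ in $\partial N$, and consider only maps extending these.
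\begin{enumerate}[(i)]
\item For $r \geq 2$ the cube $S \mapsto \Emb(\coprod_{i \in S}Q_i,N)$ is $(3-2n+r(n-2))$-cartesian.
\item Given an embedding $Q_2 \subset N$, the square obtained by applying $\Emb(Q_1,-) \to \Imm(Q_1,-)$ to $N \setminus Q_2 \subset N$ is $(n-3)$-cartesian.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:cubes}
Let $I, J \subset \Lambda$ be disjoint, with $J$ finite and non-empty. The cube $J' \mapsto \cX(I \cup J')$, $J' \subset J$, is $0$-cartesian. If $|J| \geq 3$ it is $(3-2n+|J|(n-2))$-cartesian.
\end{proposition}
\begin{proof}
It suffices to prove this for $\cY$ in place of $\cX$, and for finite $I$. By isotopy extension, the fibre of $\cM_{L \setminus J'} \to \cM_L$ over $N$ is the space $\Emb^\theta(H_{J'},N)$ of embeddings equipped with a homotopy of $\theta$-structures, both fixed on $H_{J'} \cap \partial M_L$. (The complement of such an embedding again has an $n$-connected map to $M$.) By Lemma~\ref{lem:split} the corresponding fibre for $\cQ$ is $\Mor(K(N),\sH^{J'})$.

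Suppose first that $|J| \geq 3$. The fibres of $\Emb^\theta \to \Emb$ are products over the handles, so Theorem~\ref{thm:GK}(i) gives the stated estimate for the cube of the $\cM_{I \cup J'}$. The space $\Mor(K,\sH^{J'})$ is a fibre of $\Map(K,\sH^{J'}) \to \Oi\Theta_2(\sH^{J'})$, and these functors have degree at most $2$. So the cube of the $\cQ_{I \cup J'}$ is cartesian, and the estimate holds for $\cY$. It is at least $n-3 \geq 0$.

Next let $J=\{i,j\}$. For $N \in \cY(I \cup j)$ let $\Phi(N)$ be the fibre of $\cY(I) \to \cY(I \cup j)$ over $N$. It is the fibre of $\Emb^\theta(H_j,N) \to \Mor(K(N),\sH)$ over the projection to the $j$th summand. We must show that $\Phi(N) \to \Phi(N \cup H_i)$ is onto on $\pi_0$. Consider
$$\Emb^\theta(H_j,N) \lra \Map_M(H_j,N) \lra \Map(K(N),\sH) \longleftarrow \Mor(K(N),\sH),$$
where $\Map_M$ denotes maps over $M$ with the same boundary condition. Applying each arrow to $N \subset N \cup H_i$ gives a square.

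Since $TN=\ell^*TM$, immersion theory shows that the first arrow is a base change of $\Emb \to \Imm$. Its square is thus $(n-3)$-cartesian by Theorem~\ref{thm:GK}(ii). Under Poincar\'e duality the second arrow is the stabilisation map
$$(\Omega^nN_x)^2 \lra (\Omega^{n}\Oi\Sigma^\infty N_x)^2.$$
This is $(n-1)$-connected by Freudenthal's theorem, so its square is $(n-2)$-cartesian. The third arrow is the inclusion of a fibre of a natural map to $\Oi\Theta_2(\sH)$, so its square is cartesian. Hence the square for $\Emb^\theta \to \Mor$ is $0$-cartesian, as required.

Finally let $J=\{j\}$. We must show that $\Phi(N)$ is non-empty. Choose an infinite set $R$ disjoint from $I \cup j$. By Theorem~\ref{thm:GRW} and Proposition~\ref{prop:labelled}, the map $\cM_{I \cup R} \to \cM_{I \cup j \cup R}(\sH)$ which attaches $(H_j,h_j)$ is a bijection on $\pi_0$, both sets being $\pi_0\cN$. So $\Phi(N \cup H_{R_0})$ is non-empty for some finite $R_0 \subset R$. By the previous case $\pi_0\Phi(N)$ maps onto $\pi_0\Phi(N \cup H_{R_0})$.
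\end{proof}

\subsection{Fundamental groups}

Homological arguments cannot detect a perfect fundamental group, so we rule one out separately.

\begin{lemma}\label{lem:solvable}
For any $I$, the fundamental groups of $\cX(I)$ are solvable.
\end{lemma}
\begin{proof}
It suffices to bound the derived length in terms of $d$ when $I$ is finite. Take a basepoint with underlying manifold $N$. The map $\pi_1\cX(I) \to \pi_1\cM_I$ has metabelian kernel, and its image acts trivially on the surgery kernel.

Let $N \to \cdots \to B_i \to B_{i-1} \to \cdots \to B_{n-1}=M$ be the Moore--Postnikov tower of $\ell$. Let $\cM^{(i)}$ be the moduli space of manifolds with structure $B_i \to BO(d)$, with the boundary condition of $N$. Let $G_i \subset \pi_1(\cM^{(i)},N)$ be the subgroup acting trivially on the surgery kernel. The components of the fibre of $\cM^{(i)} \to \cM^{(i-1)}$ form a torsor under $H^i(N,\partial N;\pi_i(N_x))$. This group is naturally the sum of a cohomology group of $(M,\partial M)$ and one of the surgery kernel, so $G_{i-1}$ acts trivially on it. Hence $G_{i-1}$ acts on the torsor by translations, and its commutator subgroup lies in the image of $G_i$. By obstruction theory $\pi_1\cS(N) \to G_d$ is onto.

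It remains to treat $\pi_1\cS(N)$. The map from $\cS(N)$ to the ordinary structure space of $N$ has a gauge group as its fibre, and this has abelian fundamental group. The fundamental group of the block structure space is metabelian by the surgery exact sequence (\cite[\S 10]{Wall}). The fibre of the map from the ordinary to the block structure space has as fundamental group a quotient of $\pi_0C(N)$, where $C$ denotes the group of concordances.

We claim $\pi_0C(N)$ is abelian. Let $N_2 \subset N$ be the union of the handles of index at most $2$ in a handle decomposition. The remaining cocores have codimension at least $3$, where concordance embeddings are isotopic to trivial ones (\cite{Hudson}). So $\pi_0C(N_2) \to \pi_0C(N)$ is onto. As $d \geq 6$, the thickening $N_2$ of a $2$-complex has the form $N' \times [0,1]$ (\cite[\S 5]{WallT}). Stacking in this interval shows that $\pi_0C(N_2)$ is abelian.
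\end{proof}

\section{A resolution of the structure space}\label{sec:res}

\subsection{Coloured moduli spaces}

\begin{definition}
A \emph{colouring} is a finite set $T$ of colours, with disjoint infinite subsets $\Lambda_t \subset \Lambda$ for $t \in T$. We write $\Lambda_T$ for their union. For $I$ disjoint from $\Lambda_T$ we set
$$\cX_T(I) = \cF_{I \cup \Lambda_T} \times_{\cA_{I \cup \Lambda_T}} \prod_{t \in T} \cA_{\Lambda_t}.$$
\end{definition}

A point of this space includes a manifold $N$ and a splitting $K(N) \simeq \sH^I \oplus \bigoplus_t K_t$. We have $\cX_\emptyset(I) = \cX(I)$. If $U$ is a set of further colours, there is a fibre sequence
\begin{equation}\label{eq:fibre}
\cX_T(I \cup \Lambda_U) \lra \cX_{T \cup U}(I) \lra \prod_{u \in U}\cA_{\Lambda_u}.
\end{equation}
The sum maps make $\cX_T(I)$ functorial for inclusions of $I$, and for all maps $f \colon T \to T'$ such that $\Lambda_t \subset \Lambda'_{f(t)}$.

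\begin{proposition}\label{prop:onecolour}
Let $0 \in T$ and $T' = T \setminus 0$. The map
$$\cX_T(I) \lra \colim_{(K_t) \in \prod_{t \in T'}\cA_{\Lambda_t}} P\Big(\sH^I \oplus \bigoplus_{t \in T'}K_t\Big),$$
given by projecting away $K_0$ and applying $\alpha$, is acyclic.
\end{proposition}

As usual the target is a colimit of finite stages, in which adding the $i$th handle adds the point $\alpha(h_i) \in P(\sH)$.

\begin{proof}
We may take $I$ finite and replace $\Lambda_t$, for $t \in T'$, by a finite subset $I_t$. Let $L$ be the union of $\Lambda_0$, $I$ and the $I_t$. We work over a point $(K_t) \in \prod \cA_{I_t}$, and put $V = \sH^I \oplus \bigoplus K_t$. The map $-\oplus V \colon \cQ_{\Lambda_0} \to \cQ_L$ commutes with the maps to $\GW$, so $\cA_{\Lambda_0} = \cA_L \times_{\cQ_L} \cQ_{\Lambda_0}$. The fibre of the source over $(K_t)$ is therefore $\cF_L \times_{\cQ_L} \cQ_{\Lambda_0}$. By Lemma~\ref{lem:split} this is the fibre of $\cM_L(V) \to \cN$ over $\nu$, and by Proposition~\ref{prop:labelled} it maps acyclically to $P(V)$.
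\end{proof}

Write $c(k) = n\lceil 2k/3 \rceil$.

\begin{corollary}\label{cor:estimate}
Suppose $T \neq \emptyset$. Then the reduced homology of $\cX_T(I)$ vanishes below degree $n$. If $U$ is a set of $k$ further colours, the total cofibre of the cube $U' \mapsto \bS[\cX_{T \cup U'}(I)]$, $U' \subset U$, is $c(k)$-connective.
\end{corollary}
\begin{proof}
Choose $0 \in T$, apply Proposition~\ref{prop:onecolour}, and consider the layers \eqref{eq:corollas}. The layer with $j=0$ contributes $\bS$, since the $\cA_{\Lambda_t}$ are acyclic. The others are $n$-connective. This proves the first claim.

For $c \in \mathrm{Cor}_{j,m}$, expand each of the $m$ factors $K_{x_s}$ in $F_c(K)$ using $K = \sH^I \oplus \bigoplus K_t$. The colimit of each resulting summand is a tensor product with one factor for each colour. By Corollary~\ref{cor:acyclic}, an unused colour contributes $\bS$ and a colour used once contributes $0$. So the total cofibre only involves summands in which every colour of $U$ is used at least twice. For these $m \geq 2k$, and hence $m-2j \geq m/3 \geq 2k/3$.
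\end{proof}

\subsection{Descent at infinite genus}

We now show that the estimate of Corollary~\ref{cor:estimate} also holds for $T=\emptyset$, provided $I$ is infinite. For this we must control the monodromy of \eqref{eq:fibre}.

\begin{lemma}\label{lem:permute}
Let $0 \notin T$ be a further colour, and let $S \subset \Lambda_0$ be finite with at least five elements. There is a pointed map $\beta \colon \cB \to \cA_{\Lambda_0}$ from an acyclic space, such that
\begin{enumerate}[(i)]
\item the image of $\pi_1\cB$ in $\pi_1\cQ_{\Lambda_0}$ is the group of even permutations of the summands of $\sH^S$;
\item the map $\cX_T(I) \to \cX_{T \cup 0}(I)$ extends to a map on $\cB \times \cX_T(I)$ covering $\beta$, naturally for inclusions of $T$ and $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a large disc $O \subset \bR^{d-1}$ which contains the attaching discs of the handles in $S$ and avoids all the others. The space of unordered configurations of $|S|$ points in $O$ has fundamental group $\Sigma_S$. Let $\cB$ be the fibre of its plus construction with respect to the alternating group.

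Moving the handles gives a family over $\cB$ of framed manifolds, each consisting of $[0,1] \times O$ with $|S|$ handles attached. Their outgoing boundaries form a family of discs with a framing of the once stabilised tangent bundle. This is classified by a map
$$\cB \lra \Omega^{d-1}\mathrm{O}(d) \hq \Diff_\partial(D^{d-1}).$$
The target has solvable fundamental groups, so this map is nullhomotopic. After attaching a family of cylinders we may thus assume that the outgoing boundary is constant.

Gluing on this family gives maps $\cB \times \cM_L \to \cM_{L \cup S}$, natural in subsets $L$ disjoint from $S$. They cover the maps
$$\cB \times \cQ_L \lra \cQ_S \times \cQ_L \lra \cQ_{L \cup S},$$
where $\cB \to B\Sigma_S \to \cQ_S$ permutes the summands. As $\cB$ is acyclic, $\cB \to \cQ_S$ lifts uniquely to a pointed map to $\cA_S$. For the same reason the gluing maps are uniquely compatible with the maps to $\cN \to \GW$. Taking fibres gives maps $\cB \times \cF_L \to \cF_{L \cup S}$ covering $\cA_S \times \cA_L \to \cA_{L \cup S}$. For $L = I \cup \Lambda_T$ these induce the maps in (ii).
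\end{proof}

\begin{proposition}\label{prop:stable}
If $I$ is infinite and $|T|=k \geq 1$, then the total cofibre of the cube $T' \mapsto \bS[\cX_{T'}(I)]$, $T' \subset T$, is $c(k)$-connective. Moreover $\cX(I)$ is simply-connected.
\end{proposition}
\begin{proof}
Write $c=c(k)$. For a finite set $J$ disjoint from $I \cup \Lambda_T$, let $X_J(I)$ be the total cofibre of the cube
$$(T',J') \longmapsto \bS[\cX_{T'}(I \cup J')], \qquad T' \subset T,\ J' \subset J.$$
We prove that $X_J(I)$ is $c$-connective for all infinite $I$, by downward induction on $|J|$. By Proposition~\ref{prop:cubes} and Lemma~\ref{lem:BM}(i), the total cofibre in the $J$-direction is $|J|$-connective when $T'=\emptyset$. By \eqref{eq:fibre} the same holds for every $T'$. This proves the claim for $|J| \geq c$.

Suppose it holds for all sets larger than $J$. Write $I = I' \sqcup \Lambda_0$ with both parts infinite, and regard $\Lambda_0$ as a new colour. By \eqref{eq:fibre}, $X_J(I)$ is the fibre of a parametrised spectrum over $\cA_{\Lambda_0}$ whose colimit is the total cofibre of the $\bS[\cX_{T' \cup 0}(I' \cup J')]$. That colimit is $c$-connective by Corollary~\ref{cor:estimate}. Suppose that the lowest non-zero homotopy group $A$ of $X_J(I)$ lies in a degree below $c$. Then its coinvariants under $G = \pi_1\cA_{\Lambda_0}$ vanish. We shall obtain a contradiction by showing that $G$ acts trivially on $A$.

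Adding the handles of $\Lambda_0$ one at a time, the cofibre of $X_J(I') \to X_J(I)$ is built from spectra $X_{J \cup i}(I'')$ with $I''$ infinite. These are $c$-connective by induction, so $A$ is in the image of $\pi_*X_J(I')$. By Lemma~\ref{lem:permute}(ii), each of the groups $\pi_1\cB$ acts trivially on this image.

Let $G' \subset G$ be the kernel of the action on $A$, and let $a,b \in G$. Their images in $\pi_1\cQ_{\Lambda_0}$ are supported on finitely many summands. By Lemma~\ref{lem:permute}(i) some $g \in G'$ moves this set of summands off itself. Then $[a,gbg^{-1}]$ lies in the kernel of $G \to \pi_1\cQ_{\Lambda_0}$, which is abelian. So $G/G'$ is metabelian. It is also perfect, as $\cA_{\Lambda_0}$ is acyclic, and hence $G'=G$. This completes the induction, and the case $J=\emptyset$ is the first claim.

For $k=1$ we learn that $\cX(I) \to \cX_T(I)$ is an isomorphism on homology in degrees at most $n-2$. By Corollary~\ref{cor:estimate}, $\cX(I)$ is therefore connected with perfect fundamental group. It is simply-connected by Lemma~\ref{lem:solvable}.
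\end{proof}

\subsection{Descent to genus zero}

Choose infinitely many disjoint infinite subsets of $\Lambda$, indexed by two copies $\bN$ and $\bN'$ of the natural numbers. In this subsection $T$ and $U$ run over the non-empty finite subsets of $\bN$ and of $\bN'$ respectively. By Corollary~\ref{cor:estimate} we may form the plus constructions $\cX_T(I)^+$.

\begin{theorem}\label{thm:descent}
The map $\cX(\emptyset) \to \lim_T \cX_T(\emptyset)^+$ is an equivalence, and these spaces are non-empty.
\end{theorem}
\begin{proof}
Each of the three maps
\begin{align}
\cX(\emptyset) &\lra \lim_U \cX(\Lambda_U), \label{eq:d1}\\
\cX(\Lambda_U) &\lra \lim_T \cX_T(\Lambda_U)^+, \label{eq:d2}\\
\cX_T(\emptyset)^+ &\lra \lim_U \cX_{T \cup U}(\emptyset)^+ \label{eq:d3}
\end{align}
is an equivalence, because the cubes obtained by restricting to $k$ indices become arbitrarily highly cartesian as $k$ grows. For \eqref{eq:d1} such a cube is a filtered colimit of composites of the $k$-cubes of Proposition~\ref{prop:cubes}. For \eqref{eq:d2} we combine Lemma~\ref{lem:BM}(ii) with Proposition~\ref{prop:stable} and Corollary~\ref{cor:estimate}, and for \eqref{eq:d3} with Corollary~\ref{cor:estimate} alone.

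Now consider
$$\cX(\emptyset) \overset{f}\lra \lim_T \cX_T(\emptyset)^+ \overset{g}\lra \lim_{T,U} \cX_T(\Lambda_U)^+ \overset{h}\lra \lim_{T,U} \cX_{T \cup U}(\emptyset)^+.$$
The composition $gf$ is an equivalence by \eqref{eq:d1} and \eqref{eq:d2}, and $hg$ is one by \eqref{eq:d3}. So $g$ has a left and a right inverse, and hence $f$ is an equivalence.

Finally, the target of $f$ is the limit of the tower of limits over $T \subset \{0, \ldots, m\}$. The tower starts at $\cX_{\{0\}}(\emptyset)^+$, which is contractible by Proposition~\ref{prop:onecolour}. Its $m$th map is a base change of
$$\cX_{\{m\}}(\emptyset)^+ \lra \lim_{T \subset \{0, \ldots, m-1\}} \cX_{T \cup m}(\emptyset)^+,$$
which is $0$-connected as for \eqref{eq:d3}. So the limit is non-empty.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

It remains to see that $\cX_T(\emptyset)^+$ is a functor of the set $T$ alone. Let $\mathcal{J}$ be the category of colourings for which $\Lambda \setminus \Lambda_T$ is infinite, with morphisms the maps $f \colon T \to T'$ such that $\Lambda_t \subset \Lambda'_{f(t)}$.

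\begin{lemma}\label{lem:local}
The forgetful functor from $\mathcal{J}$ to finite sets is the $\infty$-categorical localisation at the morphisms for which $f$ is a bijection.
\end{lemma}
\begin{proof}
By Hinich's Key Lemma (\cite[\S 1.3]{Hinich}), it suffices to show that for each chain $T_0 \to \cdots \to T_p$ the poset of its lifts to $\mathcal{J}$ is weakly contractible. Given finitely many lifts $x$, choose an infinite set $S \subset \Lambda$ which omits infinitely many elements from each of the sets $\Lambda_t$ and $\Lambda \setminus \Lambda_{T_i}$ occurring in them. There is a lift $y$ all of whose sets lie in $S$. The inequalities $x \geq x \setminus S \leq (x \setminus S) \cup y \geq y$ contract the given finite subposet.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
At each finite stage, a point of $\cX_T(\emptyset)$ gives forms $K_t$ and a point of $\Lab(N,\bigoplus K_t)$. Applying $\alpha$ gives a point of $\cR_T$. Adding a handle of colour $t$ adds the point $(\sH,\alpha(h_i))$ in colour $t$. So as in Section~\ref{sec:gc} we obtain a map $\cX_T(\emptyset) \to \cR_T^{\mathrm{gp}}$, and its composition to $\GW^T$ is trivialised because $K_t \in \cA_{\Lambda_t}$. This defines a map
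$$\cX_T(\emptyset) \lra \Oi\bk(T_+),$$
natural on $\mathcal{J}$.

Suppose $T$ has a basepoint $0$, and put $T' = T \setminus 0$. The composition of this map with $\Oi\bk(T_+) \to \Oi\bk(T'_+)$ is acyclic. Indeed it is the map of Proposition~\ref{prop:onecolour}, followed by a base change of the group completion map of the stabilised monoid $\cR_{T'}$. The group completion theorem applies to the latter because $\pi_0\cR_{T'} = \pi_0\cQ^{T'}$. Since $\bk$ is $n$-connective, we obtain
\begin{equation}\label{eq:pointed}
\cX_T(\emptyset)^+ \simeq \Oi\bk(T'_+),
\end{equation}
where $T'_+$ is $T$ regarded as a pointed set.

Consider the functor on $\mathcal{J}$ with value $\cX_T(\emptyset)^+$ for $T \neq \emptyset$ and $\cX(\emptyset)$ on the initial object. By \eqref{eq:pointed} it inverts the morphisms over bijections. By Lemma~\ref{lem:local} it descends, along with its map to $\Oi\bk(T_+)$, to a functor $\Psi$ of finite sets. By Theorem~\ref{thm:descent} we may choose a point of $\Psi(\emptyset) = \cG$, so that $\Psi$ takes values in pointed spaces.

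Now apply Proposition~\ref{prop:tower}. Its first hypothesis is Theorem~\ref{thm:descent}. The second is \eqref{eq:pointed} together with Theorem~\ref{thm:graphs}, where $a$ runs over graphs $\Gamma$, and
$$G_a = \Aut(\Gamma), \qquad S_a = E, \qquad E_a = \Map(\Gamma,M)^{-\tau_\Gamma}.$$
The fibres of the resulting tower are the spaces $\Oi\bG_\Gamma(M)$.
\end{proof}

\section{Closed aspherical manifolds}\label{sec:hyp}

We first recall what is known about $\GW(M)$ rationally, writing $\pi=\pi_1M$. By the weight theorem of \cite{HS}, it is the Grothendieck--Witt space of perfect $\bS[\Omega M]$-modules with the quadratic functor $\Theta_2 \circ D$. By \cite{Nine}, its rational homotopy groups are therefore sums of rationalised quadratic $L$-groups of $\bZ[\pi]$ and of summands of $K_*(\bS[\Omega M]) \otimes \bQ$ in the same degree. By \cite{G1}, the relative group $K_{j+1}(\bS[\Omega M] \to \bZ[\pi]) \otimes \bQ$ is the relative cyclic homology $HC_j(C_*(\Omega M;\bQ) \to \bQ[\pi])$.

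If $\pi$ is torsion-free and word-hyperbolic, the assembly maps for the $K$- and $L$-theory of $\bZ[\pi]$ are isomorphisms (\cite{BLR, BL}). With Borel's computation of $K_*(\bZ) \otimes \bQ$ (\cite{Borel}), this shows that these groups have finite rank in each degree.

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
Let $M = W \setminus \mathrm{int}\, D^d$. All homology and homotopy groups will be rational. The fibre of $B\Diff_\partial(M) \to B\Diff(W)$ is the frame bundle of $W$, whose higher homotopy groups are finite-dimensional. By \eqref{eq:structure} and Theorem~\ref{thm:main} it thus suffices to prove the assertion for $\bG_\Gamma(M)$, for $\cL(M)$ and for $B\hAut_\partial(TM)$.

The universal cover of $M$ is equivalent to $\bigvee_\pi S^{d-1}$. Hence $H_*(\Omega M)$ is the free product $\bQ[\pi] * \bQ[t]$ with $|t|=d-2$, and in positive degrees it is free as a $\bQ[\pi]$-bimodule. Also, the homology of $M$ with coefficients in a projective $\bQ[\pi]$-module lies in degrees $0$ and $d-1$.

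Let $\Gamma$ be a graph with $|E|-|V|=w$, and consider the Serre spectral sequence of
$$(\Omega M)^{w+1} \lra \Map(\Gamma,M) \lra M$$
with coefficients twisted by the orientation of $\tau_\Gamma$. The homology of the fibre lies in degrees $(d-2)m$, and is a free $\bQ[\pi]$-module for $m \geq 1$. For $m=0$ it is a sum of modules induced from the centralisers of tuples in $\pi$. The trivial tuple makes a finite-dimensional contribution. All other centralisers are trivial or infinite cyclic, and contribute in degrees $0$, $1$ and $d-1$. So the homology of $\Map(\Gamma,M)$ is finite-dimensional outside the degrees $(d-2)m$ and $(d-2)m+1$, $m \geq 0$. By \eqref{eq:bottom} the Thom isomorphism shifts degrees by a number between $(d-3)w$ and $(d-1)w-1$. This places the exceptional degrees in the band numbered $w+m$.

Next, $\cN(M)$ has finite-dimensional homotopy groups, so for $\pi_j\cL(M)$ we need only consider the relative group $HC_j$ above. Filter $C_*(\Omega M;\bQ)$ by its connective covers. The associated graded is $\bQ[\pi] * \bQ[t]$, whose cyclic homology in weight $m \geq 1$ is the space of cyclic words with $m$ letters $t$, in degree $(d-2)m$. So the relative group vanishes unless $j=(d-2)m$, which lies in the $m$th band.

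Finally, $\hAut_\partial(TM)$ differs from $\hAut_\partial(M)$ by a gauge group, which has finite-dimensional homotopy groups. By obstruction theory, $\pi_j B\hAut_\partial(M)$ is built from subquotients of the groups $H^p(M,\partial M;\pi_{p+j-1}M)$. The higher homotopy groups of $M$ are projective $\bQ[\pi]$-modules lying in degrees $(d-2)m+1$. By Poincar\'e duality only $p=1$ and $p=d$ can contribute. So $j$ has the form $(d-2)m$ or $(d-2)m+1$, and again lies in a band.
\end{proof}

\end{document}
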